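\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\PM}{\mathrm{PM}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Win}{Win}

\title{Smooth Images of the Cantor Set that Fail Spectral Synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

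\begin{document}

\begin{abstract}
By a theorem of Herz, the ternary Cantor set is a set of spectral synthesis. We show that it has an image under a $C^\infty$ diffeomorphism, arbitrarily close to the identity, that is not. The same conclusion holds for every non-trivial self-similar set of uniqueness. As a corollary, synthesis can fail for the attractor of a smooth, strongly separated iterated function system on the line.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}
Let $A(\R)$ be the Banach algebra of Fourier transforms of integrable functions. A closed set $E\subset\R$ is a \emph{set of synthesis} if every $f\in A(\R)$ that vanishes on $E$ is a limit in $A(\R)$ of functions that vanish near $E$. The basic uncountable nowhere dense example is the ternary Cantor set, by a theorem of Herz \cite{Herz}.

Do all dynamically defined Cantor sets on the line obey synthesis? We show that they do not, even if they are smoothly conjugate to Herz's example.

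\begin{thm}\label{thm:main}
Let $\theta>1$ be a Pisot number, and let $K$ be the attractor of a finite iterated function system
\begin{equation}\label{eq:IFS}
x\mapsto \theta^{-l_j}x+a_j,\qquad l_j\in\N,\quad \gcd(l_j)=1,\quad a_j\in\mathbb Q(\theta).
\end{equation}
Assume that $K$ has Lebesgue measure zero and is not a singleton. Then for every $p\in\N$ and $\e>0$ there is a $C^\infty$ diffeomorphism $g$ of $\R$ such that:
\begin{enumerate}
\item $\norm{g-\id}_{C^p}\leq\e$;
\item $g'=1$ on $K$, and all higher derivatives of $g$ vanish on $K$;
\item $g(K)$ is not a set of synthesis.
\end{enumerate}
\end{thm}

Integers $\theta\geq2$ count as Pisot numbers, so all missing-digit Cantor sets are covered. By a theorem of Varj\'u and Yu \cite[Theorem 1.4]{VY}, the sets in Theorem \ref{thm:main} are, up to similarity, exactly the non-trivial self-similar sets of uniqueness with positive contraction ratios. The proof uses only two properties of $K$: it is an $H^{(d)}$-set, and it contains a translate of a symmetric Cantor set. The conclusion holds for every compact set with these properties, which are defined in Section \ref{sec:outline}.

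\begin{cor}\label{cor:main}
There is a pair of $C^\infty$ contractions $\phi_0,\phi_1$ of $\R$, satisfying the strong separation condition, whose attractor $E$ is not a set of synthesis. The set $E$ is Ahlfors regular of dimension $\log2/\log3$. At every point of $E$, each $\phi_i$ agrees to infinite order with a similarity of ratio $1/3$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to the ternary Cantor set with $p=1$ and $\e=1/4$, and conjugate the maps $x/3$ and $(x+2)/3$ by $g$. The resulting maps have derivative at most $5/9$, and their attractor is $g(K)$. Separation and Ahlfors regularity are preserved since $g$ is bi-Lipschitz. The last assertion follows from (2) and the chain rule.
\end{proof}

Our maps are not real analytic. In particular, we do not decide whether the symmetric Cantor sets with a constant non-Pisot ratio obey synthesis.

\subsection{Prior results}
The first set of non-synthesis was the unit sphere in $\R^3$, found by Schwartz \cite{Schwartz}. Malliavin \cite{Malliavin} proved that such sets exist on the line, and Varopoulos \cite{Varopoulos} gave another proof using tensor algebras. His method shows that the ternary Cantor set has closed \emph{subsets} that fail synthesis. K\"orner \cite{Korner} constructed a Helson set of non-synthesis. Kaufman \cite{Kaufman73} gave a different construction, which was simplified by Kahane \cite[pp.~213--216]{KS} and developed further by Lev and Olevskii \cite{LO}. In these arguments on the line the set is cut out as a level set, or as an intersection of sets on which certain trigonometric polynomials are large or small. Its geometry is not prescribed in advance. In the plane, Domar \cite{Domar} constructed a $C^\infty$ curve of non-synthesis.

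For prescribed Cantor sets, the classical results go in the other direction. Herz's theorem was extended by Meyer \cite{Meyer} to the symmetric Cantor sets of constant ratio $1/\theta$, for every Pisot number $\theta>2$. These proofs rest on exact arithmetic relations, and they give no information about smooth images. Theorem \ref{thm:main} shows that for each of these sets the conclusion itself is destroyed by a suitable arbitrarily small smooth change of variable. We know of no earlier example of a self-conformal Cantor set that fails synthesis.

Non-linear images of Cantor sets have mostly been studied in connection with Fourier decay. Kaufman \cite{Kaufman84} showed that the image of the Cantor measure under a map with $g''>0$ has polynomial decay. Curvature is absent in our setting, by (2). The system in Corollary \ref{cor:main} has constant derivative on its attractor, like the pseudo-affine systems whose Fourier decay is studied by Algom, Ben Ovadia, Rodriguez Hertz and Shannon \cite{ABRS}.

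Our proof is closest to \cite{Korner,Kaufman73,KS,LO}. From these works we take the idea of producing functions of bounded norm with prescribed signs, while controlling a pseudomeasure by means of a signed average of product measures. There, the signs are achieved by discarding the points at which they come out wrong. We may not discard any point of $K$, and can only translate its pieces slightly. The new ingredient that makes this sufficient is a probabilistically checkable proof, written into the translations. The tools used to build it are standard in theoretical computer science, and are credited in Section \ref{sec:separation}.

\subsection{On the proof of Theorem \ref{thm:main}}\label{sec:outline}
The proof has two main ingredients. We first introduce the terms needed to state them.

For a finite measure $S$ write $\widehat S(\xi)=\int e^{2\pi i\xi\cdot x}\,dS(x)$ and $\norm{S}_{\PM}=\sup|\widehat S|$. Let $B(\R)$ be the algebra of functions $\widehat\nu$, where $\nu$ is a finite complex measure on $\R$, with norm $\norm{\widehat\nu}_B=\norm{\nu}_{\TV}$. It contains $A(\R)$ as a closed ideal, and Fubini's theorem gives
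\begin{equation}\label{eq:duality}
\Big|\int f\,dS\Big|\leq\norm{f}_B\norm{S}_{\PM}.
\end{equation}

A sequence $V_n\in\R^d$ is \emph{normal} if $|k\cdot V_n|\to\infty$ for every $k\in\Z^d\setminus\{0\}$. Let $F$ be a non-empty proper closed subset of $\T^d=\R^d/\Z^d$. A compact set $K\subset\R$ is \emph{of type $F$} if, for some normal sequence,
\begin{equation}\label{eq:type}
\sup_{x\in K}\dist(xV_n,F)\longrightarrow0 .
\end{equation}
Sets of some type $F\subset\T^d$ are the $H^{(d)}$-sets of Piatetski-Shapiro, with real frequencies allowed. For the ternary Cantor set one can take $d=1$, $V_n=3^n$ and $F=K \bmod 1$.

Let $t_j>0$ satisfy $t_j>\sum_{i>j}t_i$ for all $j\geq1$. Put
\[
\Sigma_n=\Big\{\sum_{j>n}b_jt_j:\ b_j\in\{0,1\}\Big\},
\]
and let $\mu_n$ be the law of this sum when the $b_j$ are independent and uniform. We call $\Sigma_0$ a \emph{symmetric Cantor set}. One such sequence $(t_j)$ is fixed throughout. A real measure is \emph{elementary} if it is a finite sum $\sum_ic_i\,\delta_{x_i}*\mu_{n_i}$ whose \emph{pieces} $x_i+\Sigma_{n_i}$ are pairwise disjoint. The pieces can always be subdivided so as to have arbitrarily small diameter.

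Finally, write $[Q]=\{0,\dots,Q-1\}$. We regard $y\in\Z^{dN}$ as a word $(y_1,\dots,y_N)$ with letters $y_a\in\Z^d$. For $z\in[Q]^{dN}$, $H\geq Q$ and $\delta\in(0,1)$, let
\[
\mathcal N_{H,\delta}(z)=\big\{y\in\Z^{dN}:\ |y|\leq H,\ \ \#\{a:y_a\neq z_a\}\leq\delta N\big\}.
\]

The first ingredient says that any two disjoint compact subsets of $K$ can be separated by a function of \emph{bounded} norm, after the pieces of $K$ have been moved by tiny translations. It tolerates a small proportion of errors in the translations.

\begin{thm}\label{thm:separation}
For every non-empty proper closed $F\subset\T^d$ there are $C\geq1$, $Q\in\N$ and $\delta\in(0,1)$ with the following property. Let $K$ be of type $F$, and let $K^+,K^-\subset K$ be disjoint and compact. Then for arbitrarily large $N$ there is a locally constant map $z:K\to[Q]^{dN}$ such that, for every $H\geq Q$ and $\e>0$, there are $\tau\in[0,\e]^{dN}$ and $c\in B(\R)$ satisfying:
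\begin{enumerate}
\item[(a)] $\norm{c}_B\leq C$ and $0\leq c\leq1$;
\item[(b)] $c(x+\tau\cdot y)\geq7/8$ for $x\in K^+$ and $y\in\mathcal N_{H,\delta}(z(x))$;
\item[(c)] $c(x+\tau\cdot y)\leq1/8$ for $x\in K^-$ and $y\in\mathcal N_{H,\delta}(z(x))$;
\item[(d)] the set $K+\{\tau\cdot y:\ y\in\Z^{dN},\ |y|\leq H\}$ is of type $F$.
\end{enumerate}
\end{thm}

Moving the pieces of a signed measure may greatly increase its Fourier transform. The second ingredient uses the tolerated errors to prevent this.

\begin{prop}\label{prop:noise}
Let $d,Q\in\N$, $\delta\in(0,1)$ and $\eta>0$. Let $S$ be an elementary measure supported on a compact set $K\subset\R$ with empty interior. For all sufficiently large $N$ there are $H\geq Q$ and a finitely supported probability measure $\Lambda$ on $\Z^{dN}$ with the following property. For every locally constant $z:K\to[Q]^{dN}$ there are an elementary measure $T$ on $K$ and a locally constant $y:K\to\Z^{dN}$, with $y(x)\in\mathcal N_{H,\delta}(z(x))$ for all $x\in K$, such that
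\begin{equation}\label{eq:noise}
\Big|\int e\big(\xi x+\omega\cdot y(x)\big)\,dT(x)-\widehat S(\xi)\widehat\Lambda(\omega)\Big|\leq\eta
\qquad\text{for all }\xi\in\R,\ \omega\in\R^{dN}.
\end{equation}
\end{prop}

The main theorem follows from these two statements and the short lemmas of Section \ref{sec:prelim}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:separation} and Proposition \ref{prop:noise}}]
We may assume $\e<1/2$. By Lemma \ref{lem:selfsimilar}, $K$ is of some type $F$ and contains a translate of a symmetric Cantor set $\Sigma_0$. Take $C,Q,\delta$ from Theorem \ref{thm:separation}, and put
\[
M_k=\frac1{40C}\Big(\frac45\Big)^k .
\]
We construct functions $h_k\in C_c^\infty(\R)$, $k\geq1$, which are locally constant near $K$ and satisfy
\begin{equation}\label{eq:hk}
\norm{h_k}_{C^{p+k}}\leq2^{-k}\e .
\end{equation}
Thus $g_k=\id+h_1+\dots+h_k$ is a diffeomorphism. We require $K_k=g_k(K)$ to be of type $F$. We also construct elementary measures $S_k$ on $K_k$ and real functions $f_k\in B(\R)$ such that
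\begin{gather}
|f_k|\leq M_k\ \text{ on }K_k,\qquad \norm{f_{k+1}-f_k}_B\leq CM_k,\label{eq:fk}\\
\norm{S_k}_{\PM}<2,\qquad \int f_0\,dS_k>\frac12 .\label{eq:Sk}
\end{gather}
We start with $g_0=\id$, and take $S_0$ and $f_0$ from Corollary \ref{cor:start}.

Suppose that stage $k$ is complete. Choose $\eta>0$ such that
\[
\norm{S_k}_{\PM}+\eta<2,\qquad \int f_0\,dS_k-\eta\norm{f_0}_B>\frac12 .
\]
The set $K_k$ has empty interior by Lemma \ref{lem:normal}. Apply Theorem \ref{thm:separation} to $K_k$ and
\[
K^\pm=\{x\in K_k:\ \pm f_k(x)\geq M_k/3\},
\]
with $N$ so large that Proposition \ref{prop:noise} applies to $S_k$ and $\eta$. The theorem gives $z$, and the proposition then gives $H,\Lambda,T$ and $y$. The map $y\circ g_k$ is locally constant on $K$. Extend it to a map $\tilde y\in C_c^\infty(\R,\R^{dN})$ that is locally constant near $K$.

Only now do we choose $\tau$ and $c$, so $\tau$ may be taken as small as we wish in terms of all the preceding data. Let $\Phi(x)=x+\tau\cdot y(x)$ for $x\in K_k$, and define
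\[
h_{k+1}=\tau\cdot\tilde y,\qquad S_{k+1}=\Phi_*T,\qquad f_{k+1}=f_k-\frac{M_k}3(2c-1).
\]
For small $\tau$ we have \eqref{eq:hk}. Since $g_{k+1}=\Phi\circ g_k$ on $K$, the map $\Phi$ is a bijection from $K_k$ to $K_{k+1}$, and it is locally a translation. Hence $S_{k+1}$ is an elementary measure on $K_{k+1}$. By (d), $K_{k+1}$ is of type $F$.

Let $\Lambda_\tau$ be the image of $\Lambda$ under $y\mapsto\tau\cdot y$. Taking $\omega=\xi\tau$ in \eqref{eq:noise} gives
\[
\norm{S_{k+1}-S_k*\Lambda_\tau}_{\PM}\leq\eta .
\]
We have $\norm{S_k*\Lambda_\tau}_{\PM}\leq\norm{S_k}_{\PM}$, and $\int f_0\,d(S_k*\Lambda_\tau)\to\int f_0\,dS_k$ as $\tau\to0$. By \eqref{eq:duality} and the choice of $\eta$, the measure $S_{k+1}$ satisfies \eqref{eq:Sk} when $\tau$ is small.

The second bound in \eqref{eq:fk} holds because $(2C+1)/3\leq C$. For the first, let $x\in K_k$ and consider
\[
f_k(x)-\frac{M_k}3\big(2c(\Phi(x))-1\big).
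\]
By (a)--(c), this number lies in $[0,3M_k/4]$ if $x\in K^+$, in $[-3M_k/4,0]$ if $x\in K^-$, and in $[-2M_k/3,2M_k/3]$ otherwise. For small $\tau$ we have $|f_k\circ\Phi-f_k|\leq M_k/20$ on $K_k$. Therefore $|f_{k+1}|\leq4M_k/5=M_{k+1}$ on $K_{k+1}$. This completes the induction.

By \eqref{eq:hk}, the maps $g_k$ converge with all their derivatives to a diffeomorphism $g$ satisfying (1) and (2). By \eqref{eq:fk}, the functions $f_k$ converge in $B(\R)$, and hence uniformly, to a function $f$ with $\norm{f-f_0}_B\leq1/8$. For $x\in K$ we have $f(g(x))=\lim f_k(g_k(x))=0$. By \eqref{eq:duality} and \eqref{eq:Sk}, $\int f\,dS_k\geq1/4$ for all $k$.

Let $\chi\in C_c^\infty(\R)$ equal $1$ near $g(K)$. Then $\chi f\in A(\R)$ vanishes on $g(K)$. Suppose that $u\in A(\R)$ vanishes near $g(K)$. For large $k$ we have $u=0$ and $\chi=1$ on $K_k$, so
\[
\frac14\leq\int(\chi f-u)\,dS_k\leq2\norm{\chi f-u}_B .
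\]
Thus $\chi f$ is not a limit of such functions $u$, which proves (3).
\end{proof}

Let us describe the ideas behind the two ingredients. In Theorem \ref{thm:separation}, the translation $\tau\cdot y$ is designed so that the letter $y_a$ is visible at a certain high frequency $U_a$, as a shift of $F$ by $y_a/Q$. A function of bounded norm can inspect boundedly many of these frequencies, together with boundedly many low frequencies, and can average over a random choice of them.

One would like simply to write ``$+$'' on $K^+$ and ``$-$'' on $K^-$. This is impossible in general: any two translates of the ternary Cantor set in $\T$ intersect, so no bit can be read with certainty. What can be read is a list of boundedly many candidates for each symbol, and the length of the list does not depend on the size of the alphabet. We therefore write on each piece of $K^+$ a \emph{proof} that it belongs to $K^+$, which can be checked against the low frequencies by reading two symbols. Parallel repetition makes the chance of accepting a false proof so small that trying all the candidates does no harm. The details are in Section \ref{sec:separation}.

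For Proposition \ref{prop:noise}, keep each letter of $z$ with probability $s$, and replace it by a random letter otherwise. For $s$ near $1$ there are few errors, while for $s=0$ the law does not depend on $z$. A lemma of Kahane lets a signed average over $s$ near $1$ imitate the value $s=0$. A random colouring of the pieces of $S$ then turns this signed noise into a function of $x$. This is done in Section \ref{sec:noise}.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$. The symbol $|y|$ denotes the maximum norm of a vector, and distances on tori are taken in the corresponding metric. The total variation norm is $\norm{\cdot}_{\TV}$. We identify the field $\FF_2$ with $\{0,1\}$. We will use the fact that, for $\psi\in C^\infty(\T^n)$ and $U\in\R^n$, the function $x\mapsto\psi(xU)$ belongs to $B(\R)$ and has norm at most $\lVert\widehat\psi\rVert_{\ell^1}$, independently of $U$.

\section{Preliminaries}\label{sec:prelim}

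\subsection{Normal sequences and self-similar sets}

\begin{lem}\label{lem:normal}
Let $(V_n)$ be normal, let $J\subset\R$ be a bounded interval of positive length, and let $O\subset\T^d$ be open and non-empty. For every large $n$ there is a closed interval $J'\subset J$ of positive length such that $xV_n\in O$ for all $x\in J'$. In particular, a set of type $F$ has empty interior.
\end{lem}

\begin{proof}
For $k\in\Z^d\setminus\{0\}$ we have $\int_Je(x\,k\cdot V_n)\,dx\to0$. Hence the image of normalized Lebesgue measure on $J$ under $x\mapsto xV_n$ converges to Haar measure on $\T^d$. The first claim follows by continuity. For the second, take $O$ at positive distance from $F$.
\end{proof}

A compact subset of $\R$ with empty interior is totally disconnected. It can therefore be partitioned into finitely many relatively clopen sets of arbitrarily small diameter.

\begin{lem}\label{lem:selfsimilar}
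A set $K$ as in Theorem \ref{thm:main} is of type $F$ for some proper closed $F\subset\T^d$, and it contains a translate of a symmetric Cantor set.
\end{lem}

\begin{proof}
Let $d$ be the degree of $\theta$. Varj\'u and Yu prove the following in \cite[Section 5]{VY}, extending an argument of Salem and Zygmund. After replacing $K$ by an affine image, there are real numbers $r_n\to\infty$ and a proper compact set $F\subset\T^d$ such that
\[
r_nx\,(1,\theta,\dots,\theta^{d-1})\in F\pmod{\Z^d}\qquad\text{for all }x\in K\text{ and all }n .
\]
The sequence $V_n=r_n(1,\theta,\dots,\theta^{d-1})$ is normal, since $1,\theta,\dots,\theta^{d-1}$ are linearly independent over $\mathbb Q$. To undo the affine change, note that if $K$ is of type $F$, then $aK+b$ is of type $F'$ for a translate $F'$ of $F$. Indeed, one can use $V_n/a$ along a subsequence on which $bV_n/a$ converges in $\T^d$.

Since $K$ is not a singleton, two of the maps \eqref{eq:IFS}, say $\phi$ and $\phi'$, have different fixed points and so do not commute. Thus $\phi\circ\phi'$ and $\phi'\circ\phi$ have the same ratio and different fixed points. Suitable iterates of them are distinct maps with a common ratio $\lambda\in(0,1/2)$. The attractor of this pair lies in $K$, and it is a translate of $\Sigma_0$ with $t_j=t\lambda^j$ for some $t>0$.
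\end{proof}

\subsection{Splitting an elementary measure}
An elementary measure can be replaced by many approximate multiples of itself with disjoint supports.

\begin{lem}\label{lem:split}
Let $S$ be elementary, let $Y$ be a finite set, let $\sigma:Y\to\R$, and let $\eta>0$. There are elementary measures $T_y$, $y\in Y$, with pairwise disjoint supports contained in $\supp S$, such that
\[
\norm{T_y-\sigma(y)S}_{\PM}\leq\eta\qquad\text{for all }y\in Y.
\]
\end{lem}

\begin{proof}
By treating each piece separately with a smaller $\eta$, we may assume $S=\mu_n$. Let $m$ be large and put $t=(t_{n+1},\dots,t_{n+m})$. Then
\[
\mu_n=2^{-m}\sum_{b\in\{0,1\}^m}\delta_{b\cdot t}*\mu_{n+m},
\]
and the summands have disjoint supports. Give each $b$ an independent uniformly random colour $\kappa(b)\in Y$, and set
\[
T_y=\sigma(y)\,|Y|\,2^{-m}\sum_{\kappa(b)=y}\delta_{b\cdot t}*\mu_{n+m}.
\]
Then $\widehat{T_y}(\xi)-\sigma(y)\widehat{\mu_n}(\xi)=\sigma(y)P_y(\xi t)\widehat{\mu_{n+m}}(\xi)$, where
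\[
P_y(\omega)=2^{-m}\sum_b\big(|Y|\,\mathbf 1_{\kappa(b)=y}-1\big)e(b\cdot\omega),\qquad\omega\in\T^m .
\]
Fix $\beta>0$. For each $\omega$, Hoeffding's inequality applied to the real and imaginary parts gives
\[
\Prob\big(|P_y(\omega)|>\beta\big)\leq4\exp\big(-2^m\beta^2/|Y|^2\big).
\]
The function $P_y$ has Lipschitz constant at most $2\pi m|Y|$, and $\T^m$ has a $\beta/(2\pi m|Y|)$-net with $\exp(O_{\beta,Y}(m\log m))$ points. By the union bound, for large $m$ some colouring has $\sup|P_y|\leq2\beta$ for all $y$. It remains to take $\beta$ small.
\end{proof}

\begin{cor}\label{cor:start}
Suppose that $K$ contains $x_0+\Sigma_0$, and let $M>0$. There are an elementary measure $S_0$ on $K$ and a real $f_0\in C_c^\infty(\R)$ with $\norm{S_0}_{\PM}\leq1$, $|f_0|\leq M$ and $\int f_0\,dS_0=1$.
\end{cor}

\begin{proof}
Let $R=1+1/M$. Lemma \ref{lem:split} gives elementary measures $T_+,T_-$ on $K$ with disjoint supports and $\norm{T_\pm\mp R\,\delta_{x_0}*\mu_0}_{\PM}\leq1/2$. Then $S_0=T_++T_-$ has $\norm{S_0}_{\PM}\leq1$. Take a real $u\in C_c^\infty(\R)$ with $|u|\leq1$ and $u=\pm1$ on $\supp T_\pm$. We have
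\[
\int u\,dS_0=\widehat{T_+}(0)-\widehat{T_-}(0)\geq2R-1\geq1/M,
\]
so $f_0=u/\int u\,dS_0$ is as required.
\end{proof}

\subsection{Parallel repetition}
A \emph{game} consists of a probability distribution on pairs of questions $(q,q')$ from two finite sets, two finite sets of answers, and a rule declaring each quadruple $(q,q',\alpha,\alpha')$ winning or losing. The first player sees only $q$ and answers $\alpha$. The second sees only $q'$ and answers $\alpha'$. The \emph{value} of the game is the largest probability of winning. Allowing the players to randomize their answers independently does not increase it.

In the \emph{$m$-fold repetition}, $m$ pairs of questions are drawn independently. Each player sees all of his own $m$ questions before answering, and all $m$ rounds must be won. We use the following theorem of Raz.

\begin{thm}[\cite{Raz}]\label{thm:raz}
For every $v<1$ and $s\in\N$ there is $\kappa<1$ with the following property. If a game has value at most $v$ and its answer sets have at most $s$ elements, then its $m$-fold repetition has value at most $\kappa^m$ for every $m$.
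\end{thm}

It is essential for us that $\kappa$ does not depend on the number of questions or on their distribution.

\section{Separation by functions of bounded norm: proof of Theorem \ref{thm:separation}}\label{sec:separation}

Fix $F$, $K$ and $K^\pm$ as in Theorem \ref{thm:separation}. If $K^+$ or $K^-$ is empty we can take $z=0$, $\tau=0$ and $c$ constant, so we assume that both are non-empty. The complement of $F$ contains an open cube. Hence we can fix $Q=Q(F)$ such that
\begin{equation}\label{eq:Q}
\bigcap_{v\in[Q]^d}(F+v/Q)=\emptyset .
\end{equation}
Put $L=Q^d$.

\subsection{Reading a symbol up to a bounded list}
The first lemma is an instance of zero-error list decoding, in the sense of Elias \cite{Elias}.

\begin{lem}\label{lem:list}
For every finite set $\mathcal A$ there are $\ell\in\N$, $r_1>0$, words $u(\alpha)\in[Q]^{d\ell}$ and smooth functions $\psi_\alpha:(\T^d)^\ell\to[0,1]$, indexed by $\alpha\in\mathcal A$, such that $\sum_\alpha\psi_\alpha\leq L$ everywhere, and $\psi_\alpha=1$ at all points within distance $r_1$ of $F^\ell+u(\alpha)/Q$.
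\end{lem}

\begin{proof}
Index the $\ell$ coordinates by all maps $j:\mathcal A\to[Q]^d$, and put $u(\alpha)_j=j(\alpha)$. Any $L$ distinct elements of $\mathcal A$ are mapped onto $[Q]^d$ by some $j$. By \eqref{eq:Q}, any $L$ of the compact sets $F^\ell+u(\alpha)/Q$ therefore have empty intersection. The same is true of their $2r_1$-neighbourhoods when $r_1$ is small. Choose $\psi_\alpha$ supported in these neighbourhoods.
\end{proof}

\subsection{Low frequencies}
Next we define a random bit, depending on the position of a point, that tells each piece of $K^+$ apart from each piece of $K^-$ with definite probability.

\begin{lem}\label{lem:bits}
For every $\beta\in(0,1)$ there is $C_\beta$, depending only on $\beta$, such that the following objects exist:
\begin{itemize}
\item a finite family $W=W^+\sqcup W^-$ of disjoint clopen subsets of $K$, where $W^\pm$ covers $K^\pm$;
\item a random function $\gamma:W\to\FF_2$, and a number $r_2>0$;
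\item for each possible value of $\gamma$, a function $\varphi_\gamma\in B(\R)$ with $0\leq\varphi_\gamma\leq1$ and $\norm{\varphi_\gamma}_B\leq C_\beta$.
\end{itemize}
They satisfy
\begin{align}
\Prob\big(\gamma(v)\neq\gamma(w)\big)&\geq1/3&&\text{for }v\in W^+,\ w\in W^-,\label{eq:differ}\\
\E\,|\varphi_\gamma(x)-\gamma(w)|&\leq\beta&&\text{for }w\in W,\ x\in\R,\ \dist(x,w)\leq r_2.\label{eq:approx}
\end{align}
\end{lem}

\begin{proof}
Let $\Delta=\dist(K^+,K^-)$, $R=2/\Delta$ and $r_2=\beta/(16R)<\Delta$. Partition $K$ into clopen sets of diameter at most $r_2$, and let $W^\pm$ consist of those that meet $K^\pm$. No set meets both. Choose $x_w\in w\cap K^\pm$ for $w\in W^\pm$. Let $\xi\in[0,R]$ and $t\in\T$ be independent and uniform, and set
\[
\gamma(w)=\mathbf 1_{[0,1/2)}(\xi x_w+t\bmod1).
\]
Given $\xi$, the probability that $\gamma(v)\neq\gamma(w)$ is $2\dist(\xi(x_v-x_w),\Z)$. The function $2\dist(\cdot,\Z)$ has mean $1/2$ over a period, and so has mean at least $1/3$ over $[0,X]$ for every $X\geq2$. Since $R|x_v-x_w|\geq2$, we get \eqref{eq:differ}.

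Fix a smooth $\chi:\T\to[0,1]$ that agrees with $\mathbf 1_{[0,1/2)}$ at distance at least $\beta/8$ from $\{0,1/2\}$. Define
\[
\varphi_\gamma(x)=\E\big[\chi(\xi x+t)\mid\gamma\big]=\sum_{k\in\Z}\widehat\chi(k)\,\E\big[e(kt)e(k\xi x)\mid\gamma\big].
\]
Then $\norm{\varphi_\gamma}_B\leq C_\beta:=\norm{\widehat\chi}_{\ell^1}$. If $\dist(x,w)\leq r_2$, then $|\xi(x-x_w)|\leq\beta/8$. Hence $\chi(\xi x+t)=\gamma(w)$ unless $\xi x_w+t$ is within $\beta/4$ of $\{0,1/2\}$. This event has probability $\beta$, and \eqref{eq:approx} follows.
\end{proof}

\subsection{A test for membership in \texorpdfstring{$W^+$}{W+}}
The following test combines the linearity test of Blum, Luby and Rubinfeld \cite{BLR}, analysed as in \cite{BCHKS}, with the multiplication test for the long code of Bellare, Goldreich and Sudan \cite{BGS}. Checking a proof against an input that is only sampled is the idea of a proof of proximity, or assignment tester \cite{BGHSV,DR}. We include the short argument.

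Let $\mathcal X$ be the algebra of all functions $W^+\to\FF_2$. Let $q=(X,Y,Z,\gamma)$, where $X,Y,Z\in\mathcal X$ are uniform, $\gamma$ is as in Lemma \ref{lem:bits}, and all four are independent. Associate to $q$ the seven elements
\[
(q_1,\dots,q_7)=\big(X,\ Y,\ X+Y,\ Z,\ Z+XY,\ Z+1,\ Z+\gamma|_{W^+}\big)
\]
of $\mathcal X$. Each of them is uniformly distributed. We say that $\alpha\in\FF_2^7$ \emph{passes with input} $b\in\FF_2$ if
\begin{equation}\label{eq:test}
\alpha_3=\alpha_1+\alpha_2,\qquad\alpha_5=\alpha_4+\alpha_1\alpha_2,\qquad\alpha_6=\alpha_4+1,\qquad\alpha_7=\alpha_4+b .
\end{equation}
If $w\in W^+$, then $(q_1(w),\dots,q_7(w))$ always passes with input $\gamma(w)$.

\begin{lem}\label{lem:test}
Let $w\in W^-$, and let $G:\mathcal X\to\FF_2$ be any function. With probability greater than $1/40$, the vector $(G(q_1),\dots,G(q_7))$ does not pass with input $\gamma(w)$.
\end{lem}

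\begin{proof}
Suppose that it fails with probability at most $1/40$. For $I\subset W^+$ let $G_I(X)=\sum_{v\in I}X(v)$, and let $a_I=\E(-1)^{G(X)+G_I(X)}$. The numbers $a_I$ are the Fourier coefficients of $(-1)^G$, so $\sum a_I^2=1$. The first equation in \eqref{eq:test} gives
\[
1-\frac2{40}\leq\E(-1)^{G(X)+G(Y)+G(X+Y)}=\sum_Ia_I^3\leq\max_Ia_I .
\]
Hence $G$ differs from some $G_I$ on at most a proportion $1/40$ of $\mathcal X$. As each $q_i$ is uniform, the vector $(G_I(q_i))_{i\leq7}$ fails with probability at most $8/40=1/5$.

For the linear function $G_I$, the third equation in \eqref{eq:test} reads $G_I(1)=1$. Thus $I\neq\emptyset$. The second equation says that the bilinear form
\[
(X,Y)\mapsto G_I(XY)+G_I(X)G_I(Y)
\]
vanishes at $(X,Y)$. A non-zero bilinear form over $\FF_2$ takes the value $1$ with probability at least $1/4$, so this form is identically zero. It takes the value $1$ on the indicators of two distinct elements of $I$, so $I=\{v\}$ for some $v\in W^+$. The fourth equation now reads $\gamma(v)=\gamma(w)$. By \eqref{eq:differ} it fails with probability at least $1/3$, a contradiction.
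\end{proof}

For $w\in W$ define a game $\mathcal G_w$ as follows. The first question is $q$. The second is $q'=q_i\in\mathcal X$, for an independent uniform $i\in\{1,\dots,7\}$. The answers are $\alpha\in\FF_2^7$ and $\alpha'\in\FF_2$. They win if $\alpha$ passes with input $\gamma(w)$, and $\alpha'=\alpha_j$ for every $j$ with $q_j=q'$. The distribution of the questions does not depend on $w$.

If $w\in W^+$, the \emph{honest answers} $\alpha=(q_j(w))_{j\leq7}$ and $\alpha'=q'(w)$ always win. If $w\in W^-$, the value of $\mathcal G_w$ is at most $1-1/280$. Indeed, let $G$ be the strategy of the second player. On the event in Lemma \ref{lem:test}, either $\alpha$ does not pass, or $\alpha_j\neq G(q_j)$ for some $j$. In the latter case $i=j$ with probability $1/7$.

By Theorem \ref{thm:raz}, we can therefore fix $m$, \emph{depending only on $L$}, such that
\begin{equation}\label{eq:value}
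\text{the $m$-fold repetition of $\mathcal G_w$ has value at most }\frac1{80L^2}\quad\text{for all }w\in W^- .
\end{equation}

\subsection{High frequencies}
Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis of $\R^d$.

\begin{lem}\label{lem:freq}
For every $N\in\N$ and $\e>0$ there are $U_1,\dots,U_N\in\R^d$ and $\tau=(\tau_{a,i})_{a\leq N,\,i\leq d}\in[0,\e]^{dN}$ such that, for every $H$, part (d) of Theorem \ref{thm:separation} holds and
\begin{equation}\label{eq:freq}
\dist\big((x+\tau\cdot y)U_a,\ F+y_a/Q\big)\leq(1+dNH)\e
\end{equation}
for all $x\in K$, $a\leq N$ and $y\in\Z^{dN}$ with $|y|\leq H$.
\end{lem}

\begin{proof}
Let $(V_n)$ be as in \eqref{eq:type}. Discarding initial terms, we may assume that $\dist(xV_n,F)\leq\e$ for all $x\in K$ and all $n$. Begin with $dN$ intervals $J_{a,i}=[0,\e]$. For $j=1,2,\dots$ in turn, use Lemma \ref{lem:normal} to choose an index $n_j$, larger than the previous ones, and to shrink every $J_{a,i}$ to a closed interval of positive length on which
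\[
\dist\big(tV_{n_j},\ \mathbf 1_{j=a}\,\mathbf e_i/Q\big)<\e/j\qquad(t\in J_{a,i}).
\]
Let $\tau_{a,i}$ lie in the intersection of the successive intervals $J_{a,i}$, and put $U_a=V_{n_a}$ for $a\leq N$. Since $y$ has integer entries, $(\tau\cdot y)U_a$ is within $dNH\e$ of $y_a/Q$ in $\T^d$. This gives \eqref{eq:freq}.

For every fixed $y\in\Z^{dN}$ we also have $(\tau\cdot y)V_{n_j}\to0$ in $\T^d$ as $j\to\infty$. The subsequence $(V_{n_j})$ is normal, so (d) follows.
\end{proof}

\subsection{Construction of the separating function}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:separation}}]
\emph{The constants.} We have already fixed $Q$, $L$ and $m$. Let
\[
\mathcal A_1=(\FF_2^7)^m,\qquad\mathcal A_2=\FF_2^m
\]
be the answer sets of the repeated game. Apply Lemma \ref{lem:list} to $\mathcal A=\mathcal A_1\sqcup\mathcal A_2$, and put
\[
\beta=\frac1{80mL^2},\qquad\delta=\frac1{12\ell},\qquad C_0=(1+2C_\beta)^m\Big(\sum_{\alpha\in\mathcal A}\lVert\widehat{\psi_\alpha}\rVert_{\ell^1}\Big)^2,\qquad C=\exp(5C_0).
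\]
All of these depend only on $F$. We use Lemma \ref{lem:bits}, and the games built from it, with this value of $\beta$.

\emph{The map $z$.} Let $(\mathbf q,\mathbf q')$ be the random pair of questions in the repeated game, and let $\gamma_1,\dots,\gamma_m$ be the copies of $\gamma$ contained in $\mathbf q$. Let $\mathcal Q$ be the disjoint union of the supports of $\mathbf q$ and $\mathbf q'$. Take any integer $D\geq|\mathcal Q|$. To each question in $\mathcal Q$, of marginal probability $\pi$, assign its own set of $\lceil D\pi\rceil$ \emph{slots}. The total number $n$ of slots satisfies $2D\leq n\leq3D$.

Given $(\mathbf q,\mathbf q')$, choose independently a uniform slot $s$ of $\mathbf q$ and a uniform slot $s'$ of $\mathbf q'$. Then
\begin{equation}\label{eq:slot}
\Prob\big(s_0\in\{s,s'\}\big)\leq\frac1D\leq\frac3n\qquad\text{for every slot }s_0 .
\end{equation}
Let $N=n\ell$, which is arbitrarily large with $D$. Divide $\{1,\dots,N\}$ into $n$ blocks of length $\ell$, one for each slot. For $x\in w\in W^+$, define the block of $z(x)$ at a slot to be $u(\alpha)$, where $\alpha$ is the honest answer for $w$, round by round, to the question of that slot. Put $z=0$ on the rest of $K$. The map $z$ is locally constant.

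\emph{The function $c$.} Let $H$ and $\e$ be given. Decreasing $\e$, we may assume that
\[
(1+dNH)\e\leq\min(r_1,r_2).
\]
Take $U_1,\dots,U_N$ and $\tau$ from Lemma \ref{lem:freq}, so that (d) holds. For a slot $s$, let $\mathbf U_s\in\R^{d\ell}$ be the list of the vectors $U_a$ with $a$ in its block.

For $b\in\{0,1\}^m$, let $\Win(\mathbf q,\mathbf q',\alpha,\alpha';b)\in\{0,1\}$ indicate whether all $m$ rounds are won when $b_j$ is used as the input in round $j$. Extend it to $t\in[0,1]^m$ by
\[
\Win(\,\cdot\,;t)=\sum_{b\in\{0,1\}^m}\Win(\,\cdot\,;b)\prod_{b_j=1}t_j\prod_{b_j=0}(1-t_j).
\]
The extension takes values in $[0,1]$ and is $1$-Lipschitz in each $t_j$. Define
\begin{equation}\label{eq:c0}
c_0(x)=\E\sum_{\alpha\in\mathcal A_1}\sum_{\alpha'\in\mathcal A_2}\psi_\alpha(x\mathbf U_s)\,\psi_{\alpha'}(x\mathbf U_{s'})\,\Win\big(\mathbf q,\mathbf q',\alpha,\alpha';\varphi_{\gamma_1}(x),\dots,\varphi_{\gamma_m}(x)\big),
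\end{equation}
and let $c=1-\exp(-5c_0)$. The expectation in \eqref{eq:c0} is a finite convex combination. Since $B(\R)$ is a Banach algebra, $\norm{c_0}_B\leq C_0$ and $\norm{c}_B\leq C$. Also $c_0\geq0$, so $0\leq c\leq1$. This proves (a).

For the remaining parts write $x'=x+\tau\cdot y$, and note that $|x'-x|\leq r_2$.

\emph{Proof of} (b). Let $x\in w\in W^+$. The words $y$ and $z(x)$ differ in at most $\delta N=n/12$ blocks. By \eqref{eq:slot}, with probability at least $3/4$ they agree on the blocks of both $s$ and $s'$. On this event, let $\alpha,\alpha'$ be the honest answers for $w$. By \eqref{eq:freq} and Lemma \ref{lem:list},
\[
\psi_\alpha(x'\mathbf U_s)=\psi_{\alpha'}(x'\mathbf U_{s'})=1 .
\]
The honest answers win with the inputs $\gamma_j(w)$. Hence their term in \eqref{eq:c0}, evaluated at $x'$, is at least
\[
1-\sum_{j\leq m}|\varphi_{\gamma_j}(x')-\gamma_j(w)| .
\]
All terms in \eqref{eq:c0} are non-negative, so \eqref{eq:approx} gives $c_0(x')\geq3/4-m\beta\geq1/2$. Therefore $c(x')\geq1-\exp(-5/2)>7/8$.

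\emph{Proof of} (c). Let $x\in w\in W^-$. In the formula for $c_0(x')$, replace each $\varphi_{\gamma_j}(x')$ by $\gamma_j(w)$. By \eqref{eq:approx} and the bound $\sum_\alpha\psi_\alpha\leq L$, this changes its value by at most $L^2m\beta=1/80$.

Now consider the following randomized strategy, used by both players in the repetition of $\mathcal G_w$. On receiving his question, a player picks a uniform slot $s$ of it. He gives each answer $\alpha$ in his answer set with probability $\psi_\alpha(x'\mathbf U_s)/L$, and a fixed answer with the remaining probability. This is legitimate because $x'$ is fixed and does not depend on the questions. The modified expression for $c_0(x')$ is at most $L^2$ times the probability that these strategies win. By \eqref{eq:value} it is at most $1/80$. Thus $c_0(x')\leq1/40$, and $c(x')\leq5c_0(x')\leq1/8$.
\end{proof}

\section{Signed noise: proof of Proposition \ref{prop:noise}}\label{sec:noise}

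We begin with Kahane's lemma \cite[p.~214]{KS}; see also \cite[Section 2.4]{LO}. We recall its proof.

\begin{lem}\label{lem:kahane}
Let $I\subset(0,1)$ be a compact interval of positive length, and let $\eta>0$. There is a finite real measure $\rho$ on $I$ such that
\[
\int d\rho=1,\qquad\Big|\int s^k\,d\rho(s)\Big|\leq\eta\quad\text{for all }k\geq1 .
\]
\end{lem}

\begin{proof}
Consider the functions $\sum_{k\geq1}a_ks^k$ with real coefficients and $\sum|a_k|\leq1/\eta$. Since $\sup I<1$, they form a compact, convex, symmetric subset $\mathcal P$ of $C(I)$. Each is analytic in the unit disc and vanishes at $0$, so none equals $1$ on $I$. By the Hahn--Banach theorem there is a real measure $\rho$ on $I$ with
\[
\sup_{P\in\mathcal P}\Big|\int P\,d\rho\Big|<\int d\rho=1 .
\]
Apply this to $P(s)=s^k/\eta$.
\end{proof}

The next lemma shows that a signed measure on the words close to $z$ can have a Fourier transform that hardly depends on $z$.

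\begin{lem}\label{lem:signed}
Let $d,Q\in\N$, $\delta\in(0,1)$ and $\eta>0$. For all large $N$ there are $H\geq Q$ and a finitely supported probability measure $\Lambda$ on $\Z^{dN}$ such that, for every $z\in[Q]^{dN}$, some real measure $\sigma_z$ on $\mathcal N_{H,\delta}(z)$ satisfies
\[
\sup_{\omega\in\R^{dN}}|\widehat{\sigma_z}(\omega)-\widehat\Lambda(\omega)|\leq\eta .
\]
\end{lem}

\begin{proof}
Take $\rho$ from Lemma \ref{lem:kahane} for $I=[1-\delta/2,1-\delta/4]$ and $\eta/4$. It does not depend on $N$. Put $H=4dQN$. Let $\lambda$ be the law of the difference of two independent uniform points of $\{0,\dots,H\}^d$, and let $\Lambda=\lambda^{\otimes N}$.

We have $0\leq\widehat\lambda\leq1$. For $v\in[Q]^d$ and $t\in\R^d$,
\[
\widehat\lambda(t)\,|e(v\cdot t)-1|\leq\norm{\delta_v*\lambda-\lambda}_{\TV}\leq\frac{2dQ}H=\frac1{2N}.
\]
Writing $e(v\cdot t)-\widehat\lambda(t)=(1-\widehat\lambda(t))e(v\cdot t)+\widehat\lambda(t)(e(v\cdot t)-1)$, we obtain
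\begin{equation}\label{eq:factor}
\widehat\lambda(t)+|e(v\cdot t)-\widehat\lambda(t)|\leq1+\frac1{2N}.
\end{equation}

For $s\in I$ consider the probability measure
\[
\pi_s=\bigotimes_{a=1}^N\big(s\,\delta_{z_a}+(1-s)\lambda\big),
\qquad
\widehat{\pi_s}(\omega)=\prod_{a=1}^N\Big(\widehat\lambda(\omega_a)+s\big(e(z_a\cdot\omega_a)-\widehat\lambda(\omega_a)\big)\Big).
\]
For fixed $\omega$, the product is a polynomial in $s$ with constant term $\widehat\Lambda(\omega)$. By \eqref{eq:factor}, the absolute values of its coefficients sum to at most $(1+1/(2N))^N<2$. Hence the measure $\pi=\int\pi_s\,d\rho(s)$ satisfies $|\widehat\pi-\widehat\Lambda|\leq\eta/2$ everywhere.

Under $\pi_s$ we always have $|y|\leq H$, and the events $y_a\neq z_a$ are independent, each of probability at most $\delta/2$. By Hoeffding's inequality, $\pi_s$ gives mass at most $\exp(-\delta^2N/2)$ to the complement of $\mathcal N_{H,\delta}(z)$. Let $\sigma_z$ be the restriction of $\pi$ to $\mathcal N_{H,\delta}(z)$. Then
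\[
\norm{\sigma_z-\pi}_{\TV}\leq\norm{\rho}_{\TV}\exp(-\delta^2N/2),
\]
which is at most $\eta/2$ for large $N$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:noise}}]
Apply Lemma \ref{lem:signed} with $\eta/(2\norm{S}_{\TV}+1)$ in place of $\eta$. For large $N$ this gives $H$, $\Lambda$ and measures $\sigma_v$, $v\in[Q]^{dN}$.

Let $z$ be given, and let $S_v$ be the restriction of $S$ to the clopen subset $\{z=v\}$ of $K$. After subdividing the pieces of $S$, the map $z$ is constant on each of them. Thus every $S_v$ is elementary, and
\[
\sum_vS_v=S,\qquad\sum_v\norm{S_v}_{\TV}=\norm{S}_{\TV}.
\]
By Lemma \ref{lem:split}, there are elementary measures $T_{v,u}$, for $u\in\mathcal N_{H,\delta}(v)$, with pairwise disjoint supports, such that $\supp T_{v,u}\subset\{z=v\}$ and
\begin{equation}\label{eq:split}
\sum_{v,u}\norm{T_{v,u}-\sigma_v(\{u\})S_v}_{\PM}\leq\frac\eta2 .
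\end{equation}
Let $T=\sum_{v,u}T_{v,u}$, which is elementary. Since $K$ is totally disconnected, the sets $\supp T_{v,u}$ have pairwise disjoint clopen neighbourhoods $K_{v,u}\subset\{z=v\}$ in $K$. Define $y=u$ on $K_{v,u}$, and $y=z$ on the rest of $K$. Then $y$ is locally constant, and $y(x)\in\mathcal N_{H,\delta}(z(x))$ for all $x\in K$.

For all $\xi$ and $\omega$ we have
\[
\int e\big(\xi x+\omega\cdot y(x)\big)\,dT(x)=\sum_{v,u}\widehat{T_{v,u}}(\xi)\,e(\omega\cdot u).
\]
By \eqref{eq:split}, this is within $\eta/2$ of $\sum_v\widehat{S_v}(\xi)\widehat{\sigma_v}(\omega)$. By the choice of the $\sigma_v$, the latter sum is within $\eta/2$ of
\[
\sum_v\widehat{S_v}(\xi)\widehat\Lambda(\omega)=\widehat S(\xi)\widehat\Lambda(\omega).
\]
This proves \eqref{eq:noise}.
\end{proof}

\end{document}
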